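\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\al}{\alpha}
\newcommand{\vp}{\varphi}
\newcommand{\ot}{\otimes}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Inv}{\mathrm{Inv}}
\newcommand{\spn}{\mathfrak{sp}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sff}{\mathsf{f}}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Schubert calculus for symplectic conformal blocks]
{Schubert calculus for conformal blocks of type $C^{(1)}_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

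\begin{abstract}
We give a symplectic counterpart of Witten's enumerative interpretation of Verlinde numbers.
The dimension of a three-point conformal block of $\spn_{2n}$ at level $k$ is shown to be the
number of triples of $n\times k$ matrices that lie on three general Schubert varieties of
$\Gr(n,n+k)$ and agree on a Young diagram of prescribed size. The solutions give a basis of the
conformal block adapted to all lower levels. The count extends to any genus and any number of
points.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mathfrak g$ be a simple Lie algebra and $k$ a positive integer. To a curve with marked
points, labelled by dominant weights of level at most $k$, one attaches a finite-dimensional
space of conformal blocks \cite{TUY}. Its dimension is called a Verlinde number. The Verlinde
numbers of the projective line with three points are the fusion coefficients. They determine all
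the others, and for large $k$ they are the tensor product multiplicities of $\mathfrak g$.

In type $A$ these numbers count solutions of enumerative problems. For tensor product
multiplicities this is classical Schubert calculus \cite{Le}. For fusion coefficients it is
Witten's theorem, which relates them to the quantum cohomology of the Grassmannian
\cite{W,Ag,Be2}; see also \cite[\S3]{BGM}. Belkale \cite{Be1} showed that the solutions of a
Schubert problem even yield a basis of invariants. Buch, Kresch and Tamvakis \cite{BKT} expressed
the quantum structure constants as classical intersection numbers on flag varieties. The
enumerative interpretation underlies the quantum Horn theorem \cite{Be2} and the proofs of
strange duality in \cite{Be3,MO}.

It is natural to ask for such an interpretation in other types, and the known results fall short
of one. Belkale, Kumar and Ressayre \cite{BKR} relate intersection numbers on $G/P$ to
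invariants of a Levi subgroup, but the relation concerns multiplicity one and is not an equality
of numbers. For $\spn_{2n}$ the fusion ring is presented in \cite{BMRS,GS} as a deformation of
the cohomology ring of a Grassmannian, with no enumerative meaning for its structure constants.
Counts of isotropic subbundles are computed in \cite{CCH,Si}, but they are not identified with
symplectic Verlinde numbers. As far as we know, no enumerative problem was known to compute the
fusion coefficients of $\spn_{2n}$ in general, or even its tensor product multiplicities.

In this paper we solve this problem for $\spn_{2n}$, for all ranks, levels and weights. The
weights of level at most $k$ are the Young diagrams in an $n\times k$ rectangle. They also label
the Schubert varieties of $\Gr(n,n+k)$, whose big cell is the space of $n\times k$ matrices.
Take one matrix on each of three general Schubert varieties of dimensions $|\la|,|\mu|,|\nu|$.
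Asking the three matrices to be equal gives the Littlewood--Richardson coefficients. We ask only
that they agree on some Young diagram $\ka$ with $(|\la|+|\mu|+|\nu|)/2$ boxes, and prove that
the number of such triples is the fusion coefficient (Theorem \ref{th:main}). Each triple gives
an explicit conformal block, and these blocks form a basis. The width of $\ka$ is the first level
at which the block occurs. The number of triples with a given $\ka$ is a classical intersection
number on a flag variety of type $A$. We also count the Verlinde numbers of any genus
(Theorem \ref{th:genus}). In that case the enumerative problem is attached to a trivalent graph
rather than to a smooth curve. Orthogonal and exceptional types are not treated.

The proof has two halves. We first show that the solutions give linearly independent conformal
blocks, by adapting the determinant argument of \cite{Be1}. We then show that the numbers of
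solutions obey the same Pieri recursion as the fusion coefficients, which forces equality. For
the use of Pieri recursions to identify structure constants, compare \cite{KnT}.

Section 2 collects the facts we need on conformal blocks and Schubert varieties. In Section 3 we
set up the enumerative problem and attach an invariant form to each solution. Section 4 states
the main results and deduces them from two propositions. These are proved in Sections 5 and 6.

\section{Reviews on conformal blocks and Schubert varieties}

We work over $\C$. Fix $n,k\ge1$ and put $L=n+k$. Let $P=P_{n,k}$ be the set of partitions
contained in the rectangle $R=(k^n)$. A partition $\la$ is identified with the set of boxes
$\{(i,j)\mid j\le\la_i\}$. We write $\la^t$ for its conjugate, $\la^c$ for its complement in $R$
and $\ell(\la)$ for its length. The notation $\la\sim\rho$ means that $\la,\rho\in P$ differ by
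one box.

\subsection{Conformal blocks} \label{subsec:blocks}

Let $H=\C^n\ot\C^2$, with the symplectic form
$\omega(e_i\ot\ell,e_{i'}\ot\ell')=\delta_{ii'}\det(\ell,\ell')$. Let $V_\la$ be the irreducible
$\spn(H)$-module of highest weight $\la$. It has level at most $k$ exactly when $\la\in P$. Set
\[
\Inv_{\la\mu\nu}=\mathrm{Hom}_{\spn(H)}(V_\la\ot V_\mu\ot V_\nu,\C).
\]
For $0\ne v\in H$ the map $Y_v:b\mapsto\omega(b,v)v$ is conjugate to a highest root vector.
Choose distinct $z_1,z_2,z_3\in\C$ and put $T_v=\sum_{\al=1}^3z_\al Y_v^{(\al)}$, where
$Y_v^{(\al)}$ acts on the $\al$-th tensor factor.

\begin{prop}[\cite{FSV}, {\cite[\S4]{Bea}}] \label{prop:FSV}
For $\la,\mu,\nu\in P$, the space of conformal blocks of level $k$ on the projective line with
the points $z_1,z_2,z_3$ is
\[
\mathcal V^k_{\la\mu\nu}=\{\psi\in\Inv_{\la\mu\nu}\mid\psi\circ T_v^{k+1}=0\}.
\]
\end{prop}

The condition does not depend on $v$. Put
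$N_{\la\mu\nu}=N^{n,k}_{\la\mu\nu}=\dim\mathcal V^k_{\la\mu\nu}$. The following facts are
standard \cite{TUY,Bea,Wa}. The product $\la\cdot\mu=\sum_\nu N_{\la\mu\nu}\,\nu$ makes $\Z^P$ a
commutative associative ring with unit $\emptyset$, called the fusion ring. Multiplication by
the vector representation is given by $(1)\cdot\la=\sum_{\rho\sim\la}\rho$. Therefore
\begin{equation} \label{eq:Nrec}
N_{\la\emptyset\nu}=\delta_{\la\nu},\qquad
\sum_{\rho\sim\la}N_{\rho\mu\nu}=\sum_{\rho\sim\mu}N_{\la\rho\nu}.
\end{equation}
The Verlinde number $N_g(\la^1,\dots,\la^m)$ of genus $g$ is the coefficient of $\emptyset$ in
$\la^1\cdots\la^m(\sum_{\mu\in P}\mu^2)^g$. It can be computed from any connected trivalent
graph with first Betti number $g$ and $m$ legs labelled $\la^1,\dots,\la^m$. One labels the
inner edges by elements of $P$, multiplies the numbers $N_{\la\mu\nu}$ at the vertices, and sums
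over all labellings. This is the factorization rule.

\subsection{Grassmannians}

Let $W=\C^L$, with coordinates $y_1,\dots,y_L$, and let $\Gr=\Gr(n,W)$. We regard the space
$\Mat$ of $n\times k$ matrices as an open subset of $\Gr$, by sending $A$ to the subspace
\[
W_A=\Bigl\{y_{n+j}=\sum_{i=1}^nA_{ij}\,y_{n+1-i}\quad(1\le j\le k)\Bigr\}.
\]
For $K\subset R$ let $\C^K\subset\Mat$ be the space of matrices supported on $K$, and let
$\pi_K:\Mat\to\C^K$ be the coordinate projection.

For $\la\in P$ put $q_a=a+\la_{n+1-a}$ and $S(\la)=\{q_1<\dots<q_n\}\subset[1,L]$. A complete
flag $E$ in $W$ defines the Schubert variety
\[
\Omega_\la(E)=\{V\in\Gr\mid\dim(V\cap E_{q_a})\ge a\text{ for }1\le a\le n\}
\]
of \emph{dimension} $|\la|$. Its open cell is denoted by $\Omega^\circ_\la(E)$. Let
$\sigma_\la\in H^{2|\la|}(\Gr)$ be the basis dual to the classes $[\Omega_\la(E)]$. We identify
abelian groups by
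\begin{equation} \label{eq:wedge}
H^*(\Gr)={\bigwedge}^n\bigl(\Z[x]/(x^L)\bigr),\qquad
\sigma_\la=x^{q_1-1}\wedge\dots\wedge x^{q_n-1}.
\end{equation}

\begin{lemma} \label{lem:tangent}
To each $A\in\Omega^\circ_\la(E)\cap\Mat$ one can attach $g(A)\in GL_n$ and $h(A)\in GL_k$ so
that the following hold.
\begin{itemize}
\item[(i)] The tangent space of $\Omega^\circ_\la(E)$ at $A$ is $g(A)\,\C^\la\,h(A)$.
\item[(ii)] $A-A'\in g(A)\,\C^\la\,h(A')$ for all $A,A'\in\Omega^\circ_\la(E)\cap\Mat$.
\end{itemize}
\end{lemma}

\begin{proof}
Identify $W_A$ with the row vectors $\C^n$ by $(y_n,\dots,y_1)$. Identify $W/W_A$ with $\C^k$ by
the $k$ linear forms that define $W_A$. The flag $E$ induces complete flags on both spaces. Here
$W_A\cap E_{q_a}$ has dimension $a$, and the image of $E_{q_a}$ in $W/W_A$ has dimension
$\la_{n+1-a}$. Choose $g(A)$ so that the last $a$ rows of $g(A)^{-1}$ span $W_A\cap E_{q_a}$ for
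every $a$. Choose $h(A)$ so that its first $j$ rows span the $j$-dimensional member of the flag
on $W/W_A$ for every $j$.

With these choices, $g(A)\,\C^\la\,h(A')$ is the space of linear maps $W_A\to W/W_{A'}$ that
send $W_A\cap E_{q_a}$ into the image of $E_{q_a}$ for all $a$. For $A'=A$ this is the usual
description of the tangent space of a Schubert cell. In general the space contains the composite
$W_A\to W\to W/W_{A'}$, whose matrix is $A-A'$.
\end{proof}

\subsection{Flag varieties} \label{subsec:flags}

Let $\Fl$ be the variety of complete flags $U_1\subset\dots\subset U_L$ in $W^*$, and put
$t_q=-c_1(U_q/U_{q-1})$. For $w\in S_L$, the Schubert cell $X_w^\circ$ consists of the flags
$U_q=\langle\xi_1,\dots,\xi_q\rangle$ with
\[
\xi_q\in y_{w(q)}+\langle y_{w(q')}\mid q'>q,\ w(q')<w(q)\rangle .
\]
Write $\int_w$ for integration over its closure $X_w$. The Schubert polynomials
$\mathfrak S_w(t)$ form the basis of $H^*(\Fl)$ dual to the $[X_w]$. Let $s_j=(j\ j+1)$, acting
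on $H^*(\Fl)$ by exchanging $t_j$ and $t_{j+1}$, and let $\partial_j=(1-s_j)/(t_j-t_{j+1})$.
For $F\in H^*(\Fl)$ one has \cite{BGG,Mac}
\begin{align}
\int_wF&=\int_{ws_j}\partial_jF\qquad\text{if }w(j)>w(j+1), \label{eq:descent}\\
\int_wt_jF&=\sum_{j'>j}\int_{w\cdot(j\,j')}F-\sum_{j'<j}\int_{w\cdot(j'\,j)}F.
\label{eq:monk}
\end{align}
In Monk's formula \eqref{eq:monk} the sums run over the transpositions that lower the length of
$w$ by one. By \eqref{eq:descent}, $\int_wF=0$ if $F$ is $s_j$-invariant and $w(j)>w(j+1)$.

For $\ka\in P$ write $S(\ka)=\{q_1<\dots<q_n\}$ and
$[1,L]\setminus S(\ka)=\{p_1<\dots<p_k\}$. Define $w_\ka\in S_L$ by
\[
w_\ka(q_a)=a,\qquad w_\ka(p_j)=n+j.
\]
Since $p_j<q_{n+1-i}$ if and only if $(i,j)\in\ka$, the length of $w_\ka$ is $|\ka|$. Moreover,
$w_\ka(j)>w_\ka(j+1)$ if and only if $j\notin S(\ka)$ and $j+1\in S(\ka)$.

For $U\in\Fl$ consider the Schubert variety
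\[
\Omega^\ka(U)=\{V\in\Gr\mid\mathrm{rank}(U_q\to V^*)\le|S(\ka)\cap[1,q]|\text{ for all }q\}
\]
of \emph{codimension} $|\ka|$. Put $\vp_q=(x+t_1)\cdots(x+t_{q-1})$. By the Kempf--Laksov
formula \cite{KL,Fu}, the class of $\{(U,V)\mid V\in\Omega^\ka(U)\}$ in $H^*(\Fl)\ot H^*(\Gr)$
is the factorial Schur function. In the notation \eqref{eq:wedge} it reads
\begin{equation} \label{eq:Phi}
\Phi_\ka=\vp_{q_1}\wedge\dots\wedge\vp_{q_n}=\sum_{\la\subset\ka}\tau_{\ka/\la}\,\sigma_\la .
\end{equation}
This defines $\tau_{\ka/\la}\in H^{2(|\ka|-|\la|)}(\Fl)$. We put $\tau_{\ka/\la}=0$ if
$\la\not\subset\ka$. The class $\Phi_\ka$ is the double Schubert polynomial of the Grassmannian
permutation $w_\ka^{-1}$. Its expansion into products of single Schubert polynomials
\cite[Ch.~VI]{Mac} gives $\tau_{\ka/\la}=\mathfrak S_{w_\la^{-1}w_\ka}(t)$ for $\la\subset\ka$.

\section{Matrices agreeing on a Young diagram and invariant forms}

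Let $(\la^1,\la^2,\la^3)=(\la,\mu,\nu)\in P^3$ and $d=(|\la|+|\mu|+|\nu|)/2$. Fix general flags
$E^1,E^2,E^3$ in $W$. We say that matrices $A_1,A_2,A_3$ \emph{agree on} $\ka$ if
$\pi_\ka A_1=\pi_\ka A_2=\pi_\ka A_3$. A \emph{solution} is a triple
\[
\bA=(A_1,A_2,A_3),\qquad A_\al\in\Omega_{\la^\al}(E^\al)\cap\Mat,
\]
that agrees on some $\ka\in P$ with $|\ka|=d$. In particular, there are no solutions if
$d\notin\Z$.

\subsection{Number of solutions}

The triples agreeing on $\ka$ form a linear subspace $Z^\circ_\ka\subset\Mat^3$ of codimension
$2|\ka|$. Let $Z_\ka$ be its closure in $\Gr^3$. We apply Kleiman's theorem \cite{Kl} to the
action of $GL(W)^3$ on $\Gr^3$. The product $\prod_\al\Omega_{\la^\al}(E^\al)$ misses $Z_\ka$ if
$|\ka|>d$. If $|\ka|=d$, it meets $Z_\ka$ transversally in finitely many points, all lying in
$Z_\ka^\circ$ and in $\prod_\al\Omega^\circ_{\la^\al}(E^\al)$. A triple that agrees on two
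diagrams agrees on their union. Hence each solution determines its diagram $\ka$, which we call
its \emph{shape}.

Let $m^\ka_{\la\mu\nu}$ be the number of solutions of shape $\ka$. It is zero unless $|\ka|=d$,
and
\begin{equation} \label{eq:Zclass}
[Z_\ka]=\sum_{\la,\mu,\nu\in P}m^\ka_{\la\mu\nu}\,\sigma_\la\ot\sigma_\mu\ot\sigma_\nu .
\end{equation}

\begin{prop} \label{prop:integral}
We have
\begin{equation} \label{eq:integral}
m^\ka_{\la\mu\nu}=\int_{w_\ka}\tau_{\ka/\la}\,\tau_{\ka/\mu}\,\tau_{\ka/\nu}.
\end{equation}
Thus $m^\ka_{\la\mu\nu}=0$ unless $\ka$ contains $\la,\mu,\nu$. In that case it is the
coefficient of $\mathfrak S_{w_\ka}$ in
$\mathfrak S_{w_\la^{-1}w_\ka}\mathfrak S_{w_\mu^{-1}w_\ka}\mathfrak S_{w_\nu^{-1}w_\ka}$.
\end{prop}

\begin{proof}
The cell $X^\circ_{w_\ka}$ consists of the flags $U(C)$, $C\in\C^\ka$, given by
\[
\xi_{q_a}=y_a,\qquad \xi_{p_j}=y_{n+j}-\sum_{i=1}^nC_{ij}\,y_{n+1-i}.
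\]
The forms $y_1,\dots,y_n$ are independent on $W_A$. So $W_A\in\Omega^\ka(U(C))$ if and only if,
for every $j$, the restriction of $\xi_{p_j}$ to $W_A$ lies in the span of the $y_a$ with
$q_a<p_j$. This restriction is $\sum_i(A_{ij}-C_{ij})y_{n+1-i}$. The condition therefore says
that $\pi_\ka A=C$.

Now let
\[
\tilde Z_\ka=\{(U,V_1,V_2,V_3)\in X_{w_\ka}\times\Gr^3\mid V_1,V_2,V_3\in\Omega^\ka(U)\}.
\]
It is a locally trivial bundle over $X_{w_\ka}$ with irreducible fibre, so it is irreducible.
Its class is $(\Phi_\ka\ot\Phi_\ka\ot\Phi_\ka)\cap[X_{w_\ka}\times\Gr^3]$, the tensor product
being taken over $H^*(\Fl)$. By the first paragraph, the open part of $\tilde Z_\ka$ in
$X^\circ_{w_\ka}\times\Mat^3$ projects isomorphically onto $Z^\circ_\ka$. Hence $\tilde Z_\ka$
maps birationally onto $Z_\ka$. Pushing its class forward and comparing with \eqref{eq:Zclass}
gives \eqref{eq:integral}.
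\end{proof}

\begin{cor} \label{cor:stable}
The number $m^\ka_{\la\mu\nu}$ depends only on the four partitions, and not on the rectangle
containing them. Moreover, $m^\ka_{\la\mu\nu}=m^{\ka^t}_{\la^t\mu^t\nu^t}$.
\end{cor}

\begin{proof}
Increasing $k$ does not change the polynomials $\tau_{\ka/\la}$, and it only adds fixed points
to $w_\ka$. By \eqref{eq:descent} it does not change \eqref{eq:integral}. Next, the isomorphism
$V\mapsto V^\perp$ from $\Gr(n,W)$ to $\Gr(k,W^*)$ takes Schubert varieties of type $\la$ to
those of type $\la^t$. In suitable coordinates on $W^*$ it is the transposition of matrices.
This gives the symmetry, and with it the independence of $n$.
\end{proof}

\subsection{Invariant forms} \label{subsec:forms}

Fix pairwise independent vectors $\ell_1,\ell_2,\ell_3\in\C^2$ with $\ell_1+\ell_2+\ell_3=0$. Put
$u_i=e_i\ot\ell_1\in H$, and take the Borel subalgebra stabilizing the isotropic flag spanned by
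$u_1,\dots,u_n$. Let $v_\la\in V_\la$ be a highest weight vector. Consider the $\spn(H)$-module
\[
\mathcal F=\bigwedge(H\ot\C^k),\qquad H\ot\C^k=\Mat\ot\C^2=\bigoplus_{(i,j)\in R}\C^2 .
\]
If $h\in GL_k$ has rows $h(1),\dots,h(k)$, then $\bigwedge_{(i,j)\in\la}u_i\ot h(j)$ is a highest
weight vector of weight $\la$. Here and below the boxes are taken in a fixed order. Let
$\iota_h:V_\la\to\mathcal F$ be the embedding that sends $v_\la$ to this vector.

Let $\omega_{ij}$ be the $2$-form $\det$ on the summand $\C^2$ indexed by $(i,j)$. The form
$\sum_i\omega_{ij}$ is the symplectic form of the $j$-th copy of $H$, so it is invariant. For
$\ka\in P$ put
\begin{equation} \label{eq:omega}
\omega^\ka=\prod_{j=1}^k\frac1{\ka^t_j!}\Bigl(\sum_{i=1}^n\omega_{ij}\Bigr)^{\ka^t_j}
=\sum_K\prod_{(i,j)\in K}\omega_{ij}.
\end{equation}
The last sum runs over the subsets $K\subset R$ having $\ka^t_j$ boxes in column $j$ for all $j$.

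Let $\bA$ be a solution of shape $\ka$. Lemma \ref{lem:tangent}, applied to
$A_\al\in\Omega^\circ_{\la^\al}(E^\al)$, provides triples
\[
\mathbf g(\bA)=(g_1,g_2,g_3)\in GL_n^3,\qquad\mathbf h(\bA)=(h_1,h_2,h_3)\in GL_k^3 .
\]
We define $\psi_\bA\in\Inv_{\la\mu\nu}$ by
\begin{equation} \label{eq:psi}
\psi_\bA(b_1\ot b_2\ot b_3)
=\langle\,\omega^\ka,\ \iota_{h_1}b_1\wedge\iota_{h_2}b_2\wedge\iota_{h_3}b_3\,\rangle .
\end{equation}

\section{Main result}

We keep the notation of the previous section.

\begin{theorem} \label{th:main}
Let $\la,\mu,\nu\in P_{n,k}$.
\begin{itemize}
\item[(i)] The fusion coefficient of $\spn_{2n}$ at level $k$ is the number of solutions:
\[
N^{n,k}_{\la\mu\nu}=\sum_{\ka\in P_{n,k}}m^\ka_{\la\mu\nu}.
\]
\item[(ii)] The forms $\psi_\bA$, where $\bA$ runs over the solutions, are a basis of
$\mathcal V^k_{\la\mu\nu}$. More precisely, let $\max(1,\la_1,\mu_1,\nu_1)\le l\le k$. Then the
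$\psi_\bA$ whose shape satisfies $\ka_1\le l$ are a basis of $\mathcal V^l_{\la\mu\nu}$.
\end{itemize}
\end{theorem}

By Proposition \ref{prop:integral}, part (i) writes every symplectic fusion coefficient as a sum
of classical Schubert intersection numbers. The symmetry in Corollary \ref{cor:stable} makes the
known level-rank duality $N^{n,k}_{\la\mu\nu}=N^{k,n}_{\la^t\mu^t\nu^t}$ \cite{MNRS,A} a
transposition of matrices. Further consequences follow by varying the rectangle. We put
$N^{n,k}_{\la\mu\nu}=0$ if one of the partitions is not in $P_{n,k}$.

\begin{cor} \label{cor:main}
Let $\la,\mu,\nu$ be partitions with at most $n$ parts.
\begin{itemize}
\item[(i)] $\dim\Inv_{\la\mu\nu}=\sum_{\ell(\ka)\le n}m^\ka_{\la\mu\nu}$. The stable value of this
dimension for large $n$, the Newell--Littlewood number, is $\sum_\ka m^\ka_{\la\mu\nu}$.
\item[(ii)] For $n,k\ge2$,
\[
N^{n,k}_{\la\mu\nu}-N^{n-1,k}_{\la\mu\nu}-N^{n,k-1}_{\la\mu\nu}+N^{n-1,k-1}_{\la\mu\nu}
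=\sum_{\ell(\ka)=n,\ \ka_1=k}m^\ka_{\la\mu\nu}\ge0.
\]
\item[(iii)] $N^{n,k}_{\la\mu\nu}=\dim\Inv_{\la\mu\nu}$ if and only if $m^\ka_{\la\mu\nu}=0$ for
all $\ka$ with $\ell(\ka)\le n$ and $\ka_1>k$. This is the case if
$k\ge d-\sum_{i\ge2}\max(\la_i,\mu_i,\nu_i)$.
\end{itemize}
\end{cor}

Part (iii) addresses, for $\spn_{2n}$ and three points, the question in \cite[\S4]{BGM} of when
conformal blocks and coinvariants have the same rank.

\begin{example}
Let $n=2$, $k\ge3$, $\la=\mu=(2,1)$ and $\nu=(2)$. Then $d=4$, and the possible shapes are
$(2,2)$ and $(3,1)$, with $w_\ka=3412$ and $w_\ka=31452$. Formulas \eqref{eq:Phi} and
\eqref{eq:integral} give
\[
m^{(2,2)}_{\la\mu\nu}=\int_{3412}t_1t_2(t_1+t_2)^2=1,\qquad
m^{(3,1)}_{\la\mu\nu}=\int_{31452}t_1(t_1+t_2+t_3+t_4)^3=1.
\]
Hence the fusion coefficient of $\spn_4$ is $1$ at level $2$, and $2$ at all higher levels.
\end{example}

We turn to higher genus. Let $\la^1,\dots,\la^m\in P$ and $2g-2+m>0$. An extra label $\emptyset$
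does not change the Verlinde number, so we may assume that $c=3g-3+m$ is even. Let $\Gamma$ be a
connected trivalent graph with first Betti number $g$ and $m$ legs. It has $c$ inner edges. Fix a
flag $E$. For each half-edge $\eta$ at a vertex of $\Gamma$, choose a general
$\gamma_\eta\in GL(W)$, and let $e(\eta)$ be the inner edge or leg containing $\eta$.

\begin{theorem} \label{th:genus}
The Verlinde number $N_g(\la^1,\dots,\la^m)$ of $\spn_{2n}$ at level $k$ is the number of families
$(V_e)$ of points of $\Gr$, indexed by the inner edges and legs of $\Gamma$, with the following
properties.
\begin{itemize}
\item[(i)] The point on the $i$-th leg lies in $\Omega_{\la^i}(E)$.
\item[(ii)] At each vertex $v$ the three points $\gamma_\eta V_{e(\eta)}$ lie in $\Mat$ and agree
on a diagram $\ka_v\in P$, where $2\sum_v|\ka_v|=cnk+\sum_i|\la^i|$.
\end{itemize}
\end{theorem}

The rest of this section derives these statements from Propositions \ref{prop:indep} and
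\ref{prop:rec}, whose proofs occupy Sections 5 and 6.

\begin{proof}[Proof of Theorem \ref{th:main}]
Put $M_{\la\mu\nu}=\sum_{\ka\in P}m^\ka_{\la\mu\nu}$ and
$D_{\la\mu\nu}=N_{\la\mu\nu}-M_{\la\mu\nu}$. By Propositions \ref{prop:FSV} and \ref{prop:indep},
the $\psi_\bA$ are linearly independent elements of $\mathcal V^k_{\la\mu\nu}$. Hence
$D_{\la\mu\nu}\ge0$. By \eqref{eq:Nrec} and Proposition \ref{prop:rec},
\[
D_{\la\emptyset\nu}=0,\qquad\sum_{\rho\sim\la}D_{\rho\mu\nu}=\sum_{\rho\sim\mu}D_{\la\rho\nu}.
\]
Suppose that, for some $\mu$, we have $D_{\la\mu\nu}=0$ for all $\la,\nu$. Then the left sum is
zero. The terms on the right are nonnegative, so $D_{\la\rho\nu}=0$ for all $\la,\nu$ and all
$\rho\sim\mu$. Every element of $P$ is reached from $\emptyset$ by adding boxes. Thus $D=0$,
which is (i).

By Proposition \ref{prop:indep}, the forms $\psi_\bA$ with $\ka_1\le l$ are independent and lie
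in $\mathcal V^l_{\la\mu\nu}$. By Corollary \ref{cor:stable} and part (i) at level $l$, their
number is $N^{n,l}_{\la\mu\nu}$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The number $m^\ka_{\la\mu\nu}$ vanishes unless $\ka$ contains $\la,\mu,\nu$. So the formula of
Theorem \ref{th:main}(i) holds for arbitrary partitions, with summands independent of $n$ and
$k$. Since $T_v$ is nilpotent, $\mathcal V^k_{\la\mu\nu}=\Inv_{\la\mu\nu}$ for large $k$. This
gives (i), (ii) and the criterion in (iii). Finally, if $m^\ka_{\la\mu\nu}\neq0$, then $|\ka|=d$
and $\ka_i\ge\max(\la_i,\mu_i,\nu_i)$ for all $i$. This bounds $\ka_1$ as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:genus}]
Consider the product of copies of $\Gr$ indexed by the half-edges $\eta$. Let $\Xi$ be the
subvariety given by a diagonal for each inner edge and by $\Omega_{\la^i}(E)$ for the $i$-th leg.
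Its dimension is $cnk+\sum_i|\la^i|$. For fixed $(\ka_v)$ we are intersecting a general translate
of $\Xi$ with $\prod_vZ^\circ_{\ka_v}$. As in Section 3, Kleiman's theorem shows that the number
of points is the intersection number of $\Xi$ with $\prod_vZ_{\ka_v}$. It also shows that each
family determines $(\ka_v)$.

The diagonal of $\Gr$ has class $\sum_\mu[\Omega_\mu]\times[\Omega_{\mu^c}]$. We sum over
$(\ka_v)$, using \eqref{eq:Zclass} and Theorem \ref{th:main}(i). The number of families is then
the sum of the products $\prod_vN_{\la\mu\nu}$ over all labellings in which the two halves of
each inner edge carry complementary partitions.

Now apply Theorem \ref{th:main}(i) to a triple $(\mu,\rho,R)$. Only the shape $\ka=R$ can occur,
and $\Omega_R=\Gr$. So $N_{\mu\rho R}$ is the intersection number of $\Omega_\mu$ and
$\Omega_\rho$, which is $\delta_{\rho\mu^c}$. In particular $R^2=\emptyset$ in the fusion ring.
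The sum above is therefore the factorization sum of the graph obtained from $\Gamma$ by attaching
a leg labelled $R$ to the middle of every inner edge. It equals
$N_g(\la^1,\dots,\la^m,R,\dots,R)$, with $c$ copies of $R$. As $c$ is even, this is
$N_g(\la^1,\dots,\la^m)$.
\end{proof}

\section{Proof of the linear independence}

\subsection{Statement}

We prove here the following fact about the forms \eqref{eq:psi}.

\begin{prop} \label{prop:indep}
If $\bA$ is a solution of shape $\ka$, then $\psi_\bA\circ T_v^{\ka_1+1}=0$. The forms
$\psi_\bA$, where $\bA$ runs over all solutions, are linearly independent.
\end{prop}

The first assertion is Part 1 below. Part 2 studies certain determinants, and Part 3 uses them
to prove the second assertion.

\subsection{Proof: Part 1}

Let $c_1,\dots,c_k$ be the standard basis of $\C^k$. On $\mathcal F$ we have
$Y_v=\sum_jY_{v,j}$, where $Y_{v,j}$ is the derivation induced by the action of $Y_v$ on
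$H\ot c_j$. These derivations commute. The operator $Y_{v,j}$ is contraction with the linear
form $\omega(\,\cdot\,,v)$ on $H\ot c_j$, followed by exterior multiplication by $v\ot c_j$. Thus
its image is divisible by $v\ot c_j$, and $Y_{v,j}^2=0$ because $\omega(v,v)=0$.

The maps $\iota_h$ are equivariant. So it is enough to show that the linear form
\[
b_1\ot b_2\ot b_3\longmapsto\langle\omega^\ka,b_1\wedge b_2\wedge b_3\rangle
\]
on $\mathcal F^{\ot3}$ vanishes on the image of any product of $\ka_1+1$ of the commuting
operators $Y^{(\al)}_{v,j}$. In such a product either some index $j$ exceeds $\ka_1$, or some
index $j$ occurs twice.

In the first case the exterior product is divisible by $v\ot c_j$, while $\omega^\ka$ does not
involve the $j$-th copy of $H$. So the pairing is zero. In the second case, if the two
occurrences act on the same tensor factor, we use $Y_{v,j}^2=0$. If they act on different
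factors, the exterior product contains $v\ot c_j$ twice and is zero. Hence
$\psi_\bA\circ T_v^{\ka_1+1}=0$.

\subsection{Proof: Part 2}

Let $K\subset R$ have $d$ boxes, and let $\mathbf g\in GL_n^3$, $\mathbf h\in GL_k^3$. Define
$\Theta_K(\mathbf g,\mathbf h)$ as the determinant, in the standard bases, of the map
\begin{equation} \label{eq:map}
\C^\la\oplus\C^\mu\oplus\C^\nu\longrightarrow\C^K\ot\C^2,\qquad
(B_1,B_2,B_3)\longmapsto\sum_{\al=1}^3\pi_K(g_\al B_\al h_\al)\ot\ell_\al .
\end{equation}
Both sides have dimension $2d$. The next lemma is the analogue of Belkale's observation in
\cite{Be1}.

\begin{lemma} \label{lem:diag}
Let $\bA,\bA'$ be solutions of the same shape $\ka$. Then
$\Theta_\ka(\mathbf g(\bA),\mathbf h(\bA'))\ne0$ if and only if $\bA=\bA'$.
\end{lemma}

\begin{proof}
Up to a scalar, $\ell_1+\ell_2+\ell_3=0$ is the only linear relation among the $\ell_\al$. So for
$K=\ka$, a triple $(B_\al)$ is in the kernel of \eqref{eq:map} exactly when the matrices
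$g_\al B_\al h_\al$ agree on $\ka$.

Suppose $\bA=\bA'$. By Lemma \ref{lem:tangent}(i), the kernel is the intersection of $Z_\ka^\circ$
with the tangent space of $\prod_\al\Omega^\circ_{\la^\al}(E^\al)$ at $\bA$. It is zero by
transversality.

Suppose $\bA\ne\bA'$. The nonzero triple $\bA-\bA'$ agrees on $\ka$. By
Lemma \ref{lem:tangent}(ii), its components have the form $g(A_\al)B_\al h(A'_\al)$ with
$B_\al\in\C^{\la^\al}$. So the kernel is nonzero.
\end{proof}

\subsection{Proof: Part 3}

Let $\mathbf g\in GL_n^3$. For each $\al$, the vectors $g_\al e_i\ot\ell_\al$ $(1\le i\le n)$ are
a basis of a Lagrangian subspace of $H$. Hence some $\gamma_\al\in Sp(H)$ sends $u_i$ to
$g_\al e_i\ot\ell_\al$ for all $i$. Put
\[
b(\mathbf g)=\gamma_1v_\la\ot\gamma_2v_\mu\ot\gamma_3v_\nu .
\]
If $\epsilon_{ij}$ denotes a matrix unit, then for any $h\in GL_k$
\[
\iota_h(\gamma_\al v_{\la^\al})=\bigwedge_{(i,j)\in\la^\al}(g_\al\epsilon_{ij}h)\ot\ell_\al .
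\]
By \eqref{eq:omega}, a solution $\bA$ of shape $\rho$ therefore satisfies
\begin{equation} \label{eq:value}
\psi_\bA(b(\mathbf g))=\sum_K\Theta_K(\mathbf g,\mathbf h(\bA)),
\end{equation}
where $K$ runs over the subsets of $R$ with the same column sizes as $\rho$.

Let $K_i$ be the number of boxes of $K$ in row $i$. For every $K$ in \eqref{eq:value} and every
$i$ we have $K_1+\dots+K_i\le\rho_1+\dots+\rho_i$. Equality holds for all $i$ only if $K=\rho$. So
$(K_1,\dots,K_n)\le\rho$ in the lexicographic order, with equality only for $K=\rho$. If we
multiply $g_1,g_2,g_3$ on the left by $\mathrm{diag}(\delta_1,\dots,\delta_n)$, then $\Theta_K$ is
multiplied by $\prod_i\delta_i^{2K_i}$.

Suppose now that $\sum_\bA a_\bA\psi_\bA=0$, with some $a_\bA\neq0$. Let $\ka$ be the
lexicographically largest shape of a solution with nonzero coefficient. Evaluate the relation at
$b(\mathbf g)$, rescale $\mathbf g$ as above, and take the coefficient of
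$\prod_i\delta_i^{2\ka_i}$. We obtain
\[
\sum_{\bA\text{ of shape }\ka}a_\bA\,\Theta_\ka(\mathbf g,\mathbf h(\bA))=0
\qquad\text{for all }\mathbf g\in GL_n^3 .
\]
Taking $\mathbf g=\mathbf g(\bA)$ and using Lemma \ref{lem:diag} gives $a_\bA=0$ for each $\bA$ of
shape $\ka$. This contradiction proves Proposition \ref{prop:indep}.

\section{Proof of the recursion}

\subsection{Statement}

Recall that $M_{\la\mu\nu}=\sum_{\ka\in P}m^\ka_{\la\mu\nu}$. It remains to show that these numbers
satisfy \eqref{eq:Nrec}.

\begin{prop} \label{prop:rec}
For $\la,\mu,\nu\in P$ we have
\[
M_{\la\emptyset\nu}=\delta_{\la\nu},\qquad
\sum_{\rho\sim\la}M_{\rho\mu\nu}=\sum_{\rho\sim\mu}M_{\la\rho\nu}.
\]
\end{prop}

Below, $s_j$, $\partial_j$ and $\int_w$ act on coefficients in $H^*(\Fl)$. We write
$\rho\lessdot\ka$ if $\rho,\ka\in P$ and $\rho$ is obtained from $\ka$ by removing a box. This
means that $S(\rho)$ is obtained from $S(\ka)$ by replacing an element $j+1$ with
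$j\notin S(\ka)$. In that case $w_\rho=w_\ka s_j$.

The polynomial $\vp_q$ is $s_j$-invariant unless $q=j+1$, and $\partial_j\vp_{j+1}=\vp_j$. Hence
\begin{equation} \label{eq:dPhi}
\partial_j\Phi_\ka=
\begin{cases}
\Phi_\rho&\text{if $j\notin S(\ka)$ and $j+1\in S(\ka)$, with $\rho\lessdot\ka$ as above},\\
0&\text{otherwise}.
\end{cases}
\end{equation}
Removing the boxes one at a time and using \eqref{eq:descent}, we get
$\int_{w_\ka}\Phi_\ka=\sigma_\emptyset$. That is, $\int_{w_\ka}\tau_{\ka/\emptyset}=1$. Since
$\tau_{\ka/\emptyset}$ already has the top degree, \eqref{eq:integral} shows that
$m^\ka_{\la\emptyset\nu}$ is $1$ if $\la=\nu=\ka$, and $0$ otherwise. This is the first equality
of the proposition. The second needs a vanishing lemma.

\subsection{Proof: Part 1}

\begin{lemma} \label{lem:vanish}
Let $\ka\in P$, $S=S(\ka)$ and $w=w_\ka$. Let $p\notin S$, $q\in S$ and $q\ge p+2$. Suppose that
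$F\in H^*(\Fl)$ is $s_j$-invariant for all $j$ with $p\le j<q$ and $w(j)<w(j+1)$. Then
\[
\int_wt_{p+1}t_{p+2}\cdots t_{q-1}F=0 .
\]
\end{lemma}

\begin{proof}
The values of $w$ are at most $n$ on $S$ and exceed $n$ off $S$, and $w$ is increasing on each of
these two sets. Put $F_a=t_{a+1}\cdots t_{q-1}F$, so that $F_{q-1}=F$. Let $r\in[p,q-1]$ be
maximal with $p+1,\dots,r\in S$. Call $u\in S_L$ \emph{$a$-admissible} if $u(a)>n$ and
$u(j)=w(j)$ for all $j>a$.

We claim that, for $p\le a\le r$, the number $\int_wF_p$ is a linear combination of numbers
$\int_uF_a$ with $u$ $a$-admissible. For $a=p$ take $u=w$. If $r>p$, apply \eqref{eq:monk} to the
factor $t_{p+1}$. As $p+1\in S$, no later position has a smaller value. So only permutations
$w\cdot(j\ p+1)$ with $j\le p$ and $j\notin S$ occur, and they are $(p+1)$-admissible. Now let
$p<a<r$ and let $u$ be $a$-admissible. Then $a,a+1\in S$, so $F_{a+1}$ is $s_a$-invariant and
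$u(a)>n\ge u(a+1)$. By \eqref{eq:descent},
\[
\int_uF_a=\int_ut_{a+1}F_{a+1}=-\int_{us_a}F_{a+1},
\]
and $us_a$ is $(a+1)$-admissible. The claim follows by induction.

It remains to see that $\int_uF_r=0$ for every $r$-admissible $u$. If $r=q-1$, then $r>p$ and
$r,r+1\in S$. So $F_r=F$ is $s_r$-invariant and $u(r)>u(r+1)$, and the integral is zero.

If $r<q-1$, then $r+1\notin S$. The value $u(r+1)=w(r+1)$ exceeds all earlier values of $u$, and
the later positions with a smaller value lie in $S$. By \eqref{eq:monk}, $\int_ut_{r+1}F_{r+1}$
is a sum of numbers $\int_{u'}F_{r+1}$, where $u'=u\cdot(r+1\ j)$ with $j>r+1$ and $j\in S$. Each
of these permutations has $u'(r)>n\ge u'(r+1)$. On the other hand $w(r)<w(r+1)$, so $F_{r+1}$ is
$s_r$-invariant. All the terms therefore vanish.
\end{proof}

\subsection{Proof: Part 2}

Define operators on $\Z[x]/(x^L)$ by $\se x^i=x^{i+1}$, $\sff x^i=x^{i-1}$ for $i>0$, and
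$\sff1=0$. Let them act on \eqref{eq:wedge} as derivations, and extend them
$H^*(\Fl)$-linearly. Then $(\se+\sff)\sigma_\la=\sum_{\rho\sim\la}\sigma_\rho$. By
Proposition \ref{prop:integral},
\[
\mathcal M:=\sum_{\la,\mu,\nu}M_{\la\mu\nu}\,\sigma_\la\ot\sigma_\mu\ot\sigma_\nu
=\sum_{\ka\in P}\int_{w_\ka}\Phi_\ka\ot\Phi_\ka\ot\Phi_\ka .
\]
With subscripts indicating the tensor factor, the recursion to be proved reads
\begin{equation} \label{eq:goal}
(\se_1-\se_2)\mathcal M+(\sff_1-\sff_2)\mathcal M=0 .
\end{equation}

From $\vp_{q+1}=(x+t_q)\vp_q$ we obtain
\begin{equation} \label{eq:ef}
\se\vp_q=\vp_{q+1}-t_q\vp_q,\qquad
\sff\vp_q=\sum_{p<q}t_{p+1}\cdots t_{q-1}\,\vp_p .
\end{equation}
The second formula follows by induction from $\sff\vp_{q+1}=\vp_q+t_q\,\sff\vp_q$. In the first
we have $\vp_{L+1}=x^L=0$, since the symmetric polynomials in $t_1,\dots,t_L$ of positive degree
vanish in $H^*(\Fl)$.

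The first formula in \eqref{eq:ef} gives
\[
\se\Phi_\rho=\sum_{\ka\gtrdot\rho}\Phi_\ka-\Bigl(\sum_{q\in S(\rho)}t_q\Bigr)\Phi_\rho .
\]
The last term cancels in $\se_1-\se_2$. Putting
$G_{\rho\ka}=\Phi_\ka\ot\Phi_\rho-\Phi_\rho\ot\Phi_\ka$, we get
\begin{equation} \label{eq:eM}
(\se_1-\se_2)\mathcal M=\sum_{\rho\lessdot\ka}\int_{w_\rho}G_{\rho\ka}\ot\Phi_\rho .
\end{equation}

The second formula in \eqref{eq:ef} gives
\[
\sff\Phi_\ka=\sum_{\rho\lessdot\ka}\Phi_\rho
+\sum_{\substack{p\notin S(\ka),\ q\in S(\ka)\\ q\ge p+2}}
\pm\,t_{p+1}\cdots t_{q-1}\,\Phi_{\ka(p,q)},
\]
where $S(\ka(p,q))=(S(\ka)\setminus\{q\})\cup\{p\}$. Let $p\le j<q$ and $w_\ka(j)<w_\ka(j+1)$. By
\eqref{eq:dPhi}, $\Phi_\ka$ is $s_j$-invariant. So is $\Phi_{\ka(p,q)}$. Indeed, for $j=p$ the set
$S(\ka(p,q))$ contains $j$, for $j=q-1$ it does not contain $j+1$, and otherwise it agrees with
$S(\ka)$ at $j$ and $j+1$. Lemma \ref{lem:vanish} thus applies to all coefficients of the tensor
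product of $\Phi_{\ka(p,q)}$ with two copies of $\Phi_\ka$. Hence the second sum contributes
nothing to $\sff_1\mathcal M$ or $\sff_2\mathcal M$, and
\begin{equation} \label{eq:fM}
(\sff_1-\sff_2)\mathcal M=-\sum_{\rho\lessdot\ka}\int_{w_\ka}G_{\rho\ka}\ot\Phi_\ka .
\end{equation}

Finally, fix $\rho\lessdot\ka$, with $w_\rho=w_\ka s_j$. By \eqref{eq:dPhi} we have
$\partial_j\Phi_\ka=\Phi_\rho$ and $\partial_j\Phi_\rho=0$. Therefore
\[
\partial_jG_{\rho\ka}=\Phi_\rho\ot\Phi_\rho-\Phi_\rho\ot\Phi_\rho=0,
\]
so $G_{\rho\ka}$ is $s_j$-invariant. Now \eqref{eq:descent} gives
\[
\int_{w_\ka}G_{\rho\ka}\ot\Phi_\ka=\int_{w_\rho}G_{\rho\ka}\ot\partial_j\Phi_\ka
=\int_{w_\rho}G_{\rho\ka}\ot\Phi_\rho .
\]
The sums \eqref{eq:eM} and \eqref{eq:fM} cancel term by term. This establishes \eqref{eq:goal},
and hence Proposition \ref{prop:rec}.

\end{document}
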